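\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rmq}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dv}{\operatorname{div}}

\title{Finite time formation of vacuum in capillary fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that smooth solutions of the Euler-Korteweg system can blow up in finite time, in dimension one, two and three. The capillarity is constant, or more generally smooth and positive up to vacuum. The admissible pressures include the polytropic laws with $\gamma>1$ ($\gamma>3/2$ in dimension one) and those of polynomial double well energies. The initial data are $C^\infty$, free of vacuum, and can be taken constant outside an arbitrarily small ball. The density vanishes at one point like $(T-t)^n$, where $n$ is any large integer, and the velocity gradient blows up like $1/(T-t)$. In dimension two and three the energy can be arbitrarily small. The proof combines energy estimates that are uniform up to vacuum with a topological argument.
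\end{abstract}
\tableofcontents

\section{Introduction}
\paragraph{The Euler-Korteweg model}
An inviscid fluid with internal capillarity, of density $\rho>0$ and velocity $v$, is governed by
\begin{equation}\label{EK}
\left\{
\begin{array}{l}
\partial_t\rho+\dv(\rho v)=0,\\[1mm]
\partial_tv+v\cdot\nabla v+\nabla g(\rho)=\nabla\Big(K(\rho)\Delta\rho+\frac12K'(\rho)|\nabla\rho|^2\Big),
\end{array}\right.
\qquad x\in\R^d.
\end{equation}
The function $K>0$ is the capillarity, and the pressure $P$ is given by $P'=\rho g'$. Solutions that tend to a constant state $(\rho_*,0)$ at infinity conserve the energy
\[
H=\int_{\R^d}\frac12\rho|v|^2+\frac12K(\rho)|\nabla\rho|^2+G(\rho)\,dx,\qquad G''=g',\quad G(\rho_*)=G'(\rho_*)=0.
\]
The classical case is that of a constant capillarity. It also describes shallow water with surface tension ($P=\rho^2/2$) and, for $d=1$ and $g=0$, a thin inviscid sheet of thickness $\rho$.

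Local well-posedness away from vacuum is due to Benzoni-Gavage, Danchin and Descombes \cite{BDD1,BDD2}, whose work leaves open whether smooth solutions stay smooth. This question weighs on the whole qualitative theory. In Audiard's article on multi-traveling waves \cite{Aud1}, for instance, the lack of a global theory dictates the method of construction and is singled out as the obstacle to unconditional stability.

Small irrotational data give global solutions when $d\geq3$ and $g'(\rho_*)>0$ \cite{AH}, and lower bounds on the lifespan are proved in \cite{Aud2,KTY}. If a suitable viscosity is added, there are global results for large data \cite{CH,HMZ}. The purpose of this article is to prove that for the inviscid system, large data global regularity is false.

\paragraph{Blow-up in the literature}
The examples of blow-up that we know of concern capillarities for which \eqref{EK} is a semilinear equation in disguise. When $K$ is proportional to $1/\rho$, the Madelung transform relates \eqref{EK} to the nonlinear Schr\"odinger equation \cite{CDS}. Singularities then come from zeros of the wave function, or from its own blow-up, see \cite{Aud2,MRRS}. When $d=1$ and $K=\rho^{-5}$, the Lagrangian form of \eqref{EK} is a generalized Boussinesq equation, which blows up for focusing nonlinearities \cite{Liu}.

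No such reduction is available for a constant capillarity, and we are not aware of a published proof of blow-up from smooth data without vacuum in this case. For the thin sheet equations, pinch-off in finite time was observed numerically by Pugh and Shelley \cite{PS}. Burton and Taborek \cite{BT} computed a self-similar profile for it, with an anomalous exponent.

\paragraph{The parabolic necks}
Our singularities are not self-similar. The mechanism is easiest to see for $K=1$, $g=0$; the following heuristics are not used in the proof.
\begin{itemize}
\item For any $h>0$, the neck $\rho=h+|x|^2$, $v=0$ is a steady solution.
\item If $h$ depends on time, conservation of mass imposes $v=-h'x/(d(h+|x|^2))$. In the core $|x|\sim\sqrt h$, inertia is negligible compared to capillarity as long as $|h'|^2+h|h''|\ll h$.
\item The core then opposes no resistance. Its height $h(t)$ is dictated by the surrounding fluid, and should be a rather smooth function of time, even if it is very small.
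\item The choice $h=(T-t)^n$ with $n>2$ is consistent with this regime up to time $T$.
\end{itemize}
Parabolic cores are familiar from formal studies of rupture in dissipative thin film models, see for example \cite{ABB}.

\paragraph{Main result}
We make the following assumptions.
\begin{itemize}
\item[(H1)] $K$ is smooth and positive on $[0,\infty)$.
\item[(H2)] $g$ is smooth on $(0,\infty)$, and for some $\gamma>1$, with $\gamma>3/2$ if $d=1$,
\[
\forall\,k\geq1,\ \forall\,\rho\in(0,1],\qquad |g^{(k)}(\rho)|\leq C_k\,\rho^{\gamma-1-k}.
\]
\end{itemize}
No sign is imposed on $g'$. Assumption (H2) holds for $P=\rho^\gamma$ with $\gamma$ in the stated range, and for every $g$ that is smooth up to $\rho=0$.

Fix $\rho_*>0$. We call $(\rho,v)$ a \emph{regular state} if $\rho-\rho_*$ and $v$ belong to $H^\infty=\bigcap_mH^m(\R^d)$ and $\inf\rho>0$. It is \emph{radial} if $\rho=\rho(r)$ and $v=v(r)x/r$, where $r=|x|$. For $d=1$ this means that $\rho$ is even and $v$ is odd.

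\begin{theo}\label{main}
Let $d\in\{1,2,3\}$ and assume (H1), (H2). There exists $n_0=n_0(d,\gamma)$ with the following property. Let $n\geq n_0$ be an integer, $R>0$, and $(\rho^\sharp,v^\sharp)$ a radial regular state, for example $(\rho_*,0)$. Then there is a radial regular state, equal to $(\rho^\sharp,v^\sharp)$ for $|x|\geq R$, for which the smooth solution of \eqref{EK} has a finite lifespan $T\leq R$.

On $[0,T)$, $\rho$ is bounded in $W^{2,\infty}$, $v$ is bounded in $L^\infty$, and $\rho$ is bounded away from zero outside any neighbourhood of $x=0$. There are $c,k>0$ such that, as $(t,x)\to(T,0)$ with $t<T$,
\begin{align*}
\rho(t,x)&=\big(c(T-t)^n+k|x|^2\big)\big(1+o(1)\big),\\
v(t,x)&=\frac nd\,\frac{c(T-t)^{n-1}\,x}{c(T-t)^n+k|x|^2}\,\big(1+o(1)\big)+O(|x|).
\end{align*}
Moreover $\dv v(t,0)\sim n/(T-t)$.
\end{theo}

In particular the thin sheet equations pinch off in finite time from smooth data. In dimension two and three the phenomenon has no energy threshold.

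\begin{coro}\label{dense}
Let $d\in\{2,3\}$, assume (H1), (H2), and let $\eta>0$. Every radial regular state is at distance less than $\eta$ in $H^1\times L^2$ from a regular state whose solution reaches vacuum in a time less than $\eta$. In particular there are such solutions with $|H|<\eta$.
\end{coro}

\begin{rmq}
Corollary \ref{dense} shows that in the global existence theorem of \cite{AH}, smallness of the data cannot be replaced by smallness of the energy. For $d=1$ and $g'(\rho_*)>0$, data that are small in $H^1\times L^2$ cannot reach vacuum. Our result therefore says nothing on the small data problem mentioned in \cite{Aud1}.
\end{rmq}

\begin{rmq}
The data are selected in an $n$ parameter family, and we do not claim that the blow-up is stable. Nor do we construct the self-similar solution of \cite{BT}. Pressures with $P'(0)>0$, such as the isothermal van der Waals law, are excluded by (H2), and capillarities that vanish or are singular at $\rho=0$ are excluded by (H1).
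\end{rmq}

\paragraph{Scheme of proof}
The key is to prove that $h(t)=\rho(t,0)$ has $n$ H\"older continuous derivatives, with bounds that do not degenerate as $h\to0$. We differentiate \eqref{EK} $n+1$ times with respect to time. The energy identity contains a critical term, of size $1/(T-t)$, but this term has the sign of $\partial_t\rho$, which is negative in the neck. All the other terms are subcritical, because a time derivative only costs a factor $\rho^{-1/n}$. The required pointwise bounds come from reading the equations as elliptic equations in $x$. Once $h^{(n)}$ is known to be almost constant, Brouwer's theorem lets us adjust the initial values of $h,\dots,h^{(n-1)}$ so that these functions all vanish at the same time.

Two of the tools are classical. Time derivatives and elliptic estimates were combined near vacuum by Coutand and Shkoller \cite{CS}. The topological selection of data is used for blow-up in \cite{MZ,RS}, and for unstable multi-solitons in \cite{CMM}.

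\paragraph{Plan of the article}
Section \ref{not} fixes the notations and gives the differentiated equations. Section \ref{secell} contains the elliptic estimates in the neck. The energy estimate, which is the heart of the proof, is in section \ref{secen}. Suitable initial data are built in section \ref{secdata}, and theorem \ref{main} is proved in section \ref{secproof}. The appendix contains the proof of corollary \ref{dense}.

\section{Notations, functional spaces}\label{not}
\paragraph{The local theory}
We use the following consequence of \cite[Theorem 1.1]{BDD2}, see also \cite{BDD1} for $d=1$. It is the only result on \eqref{EK} that we need.

\begin{theo}\label{lwp}
A regular state given at time $t_0$ generates a unique maximal solution on an interval $[t_0,t_{\max})$, smooth in time with values in the regular states. If $t_1<t_{\max}$, the solutions with nearby data in $H^\infty$ exist up to $t_1$ and depend continuously on the data. If $t_{\max}<\infty$, then $\|1/\rho\|_{L^\infty}+\|\rho\|_{W^{2,\infty}}+\|\nabla v\|_{L^\infty}$ is unbounded on $[t_0,t_{\max})$.
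\end{theo}

By uniqueness, radial data give radial solutions. We identify a radial vector field with its radial component. Norms, and integrals without differential, refer to the Lebesgue measure of $\R^d$.

\paragraph{Choice of the exponents}
Decreasing $\gamma$ if necessary, we assume $\gamma<2$ and set $\kappa=2\gamma-2$. By (H2) we can fix $\nu$ such that
\[
\max(0,2-d)<\nu<\min(\kappa,\,2-d/2).
\]
We set $\eps=2/n$. The condition $n\geq n_0$ means that
\begin{equation}\label{eps}
10\,\eps\leq\min\big(\nu,\ \kappa-\nu,\ 2-d/2-\nu\big).
\end{equation}
Let $b_j=\max(0,\eps j-\nu)$. Then $b_i+b_j\leq b_{i+j}$, and
\begin{equation}\label{bj}
b_0=b_1=0,\quad b_{n-1}\geq\frac d2+\eps,\quad b_n=2-\nu<\min(2,d),\quad b_{n+1}<1+\frac d2 .
\end{equation}
We also use the weight $\omega(r)=r^{1-(d+\nu)/2}$. For $r\leq1$ it satisfies $1\leq\omega\leq r^{-3/4}$, and
\begin{equation}\label{L2w}
\omega^2r^{d-1}=r^{1-\nu},\qquad \omega\,r^{-3\eps}\in L^2(r<1),\qquad r^{1-b_{n+1}}\in L^2(r<1).
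\end{equation}
Integrating $\partial_rf$ from $r$ to $1$ and using the Cauchy-Schwarz inequality, we get for radial functions
\begin{equation}\label{sob}
|f(r)|\lesssim\omega(r)\|f\|_{H^1},\qquad 0<r\leq1.
\end{equation}
Constants in $\lesssim$ may always depend on $d,n,\nu,K,g$.

\paragraph{Time derivatives}
For a radial solution we set
\[
\rho_j=\partial_t^j\rho\quad(j\geq0),\qquad M_j=-\partial_t^{j-1}(\rho v)\quad(j\geq1).
\]
The conservation of mass gives $\rho_j=\dv M_j$, that is
\begin{equation}\label{Mj}
M_j(r)=r^{1-d}\int_0^r\rho_j(z)z^{d-1}dz .
\end{equation}
The quotients $\mu_j=M_j/\rho$, $\sigma_j=\rho_j/\rho$ and $\chi_j=\partial_r\rho_j/\rho$ all obey the same rule,
\begin{equation}\label{rule}
\partial_t\mu_j=\mu_{j+1}-\sigma_1\mu_j,\qquad\partial_t\sigma_j=\sigma_{j+1}-\sigma_1\sigma_j,\qquad\partial_t\chi_j=\chi_{j+1}-\sigma_1\chi_j.
\end{equation}
Since $v=-\mu_1$ and $\partial_r\mu_1=\sigma_1-\mu_1(\chi_0+(d-1)/r)$, the second equation of \eqref{EK} reads
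\[
\partial_r\big(\Delta\rho-\Gamma(\rho)\big)=F,\qquad F=-\frac{\cN+\cQ}{K(\rho)},\qquad\Gamma(\rho)=\int_0^\rho\frac{g'(z)}{K(z)}dz,
\]
where
\begin{align*}
\cN&=-(\partial_tv+v\partial_rv)=\mu_2-2\mu_1\sigma_1+\mu_1^2\Big(\chi_0+\frac{d-1}r\Big),\\
\cQ&=K'\,\partial_r\rho\,(\Delta\rho+\partial_r^2\rho)+\frac12K''\,(\partial_r\rho)^3.
\end{align*}
When $K$ is constant, $\cQ=0$. We write $\Gamma_j,\cN_j,\cQ_j,F_j$ for the $j$-th time derivatives of $\Gamma(\rho),\cN,\cQ,F$. Thus
\begin{equation}\label{Ej}
\partial_r(\Delta\rho_j-\Gamma_j)=F_j=-\sum_{i=0}^j\binom ji\,\partial_t^{j-i}(1/K)\,(\cN_i+\cQ_i).
\end{equation}
Let $\Pi$ denote any product of factors $\sigma_l$, $l\geq1$, possibly empty. By \eqref{rule}, $\cN_j$, $\Gamma_j$ and $\cQ_j$ are linear combinations of the following terms.
\begin{itemize}
\item For $\cN_j$: $\mu_i\Pi$, $\ \mu_i\mu_{i'}\chi_k\Pi$ and $r^{-1}\mu_i\mu_{i'}\Pi$, with indices adding up to $j+2$.
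\item For $\Gamma_j$: $\rho^m\Gamma^{(m)}(\rho)\,\Pi$, with indices adding up to $j$.
\item For $\cQ_j$: $\partial_t^iK'\,\partial_r\rho_k\,(\Delta\rho_l+\partial_r^2\rho_l)$ and $\partial_t^iK''\,\partial_r\rho_k\,\partial_r\rho_l\,\partial_r\rho_{l'}$, with $i$ and the indices adding up to $j$.
\end{itemize}
By (H1) and (H2), $|\rho^m\Gamma^{(m)}(\rho)|\lesssim\rho^{\kappa/2}$ for $\rho\leq3$ and all $m\geq0$.

\section{Elliptic estimates}\label{secell}
The blow-up time will be $t=0$. For $t<0$ we set
\[
s=-t,\qquad\ell=s^{n/2},\qquad\lambda=(\ell^2+r^2)^{1/2}.
\]
Note that $s=\ell^\eps$. We measure the distance from $\rho(t,0)$ to $s^n$ by the numbers $y_j$ defined by
\begin{equation}\label{yj}
\rho_j(0)=(-\partial_s)^j(s^n)+y_j\,s^{n-j},\qquad0\leq j\leq n.
\end{equation}

In this section time is frozen. A \emph{jet} is a family $(\rho_0,\dots,\rho_{n+1},M_{n+2})$ of radial functions, with $\rho=\rho_0>0$. It need not come from a solution. We define $M_1,\dots,M_{n+1}$ by \eqref{Mj}, and $\Gamma_j,\cN_j,\cQ_j,F_j$ for $j\leq n$ by the same formulas as for solutions. Given $0<s\leq a\leq1$ and $B\geq1$, the jet is \emph{admissible on $r\leq a$} if there
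\begin{align}
&|y_j|\leq2^{-j-1},\qquad0\leq j\leq n,\label{J1}\\
&|\Delta\rho_j-2d\,\delta_{j0}|\leq r^{-b_j},\qquad0\leq j\leq n,\label{J2}\\
&|\rho_{n+1}|\leq B\omega,\qquad\|M_{n+2}/\sqrt\rho\|_{L^2(r<a)}\leq B.\label{J3}
\end{align}
In \eqref{J2} the Laplacian is taken in the sense of distributions, so that $\partial_r\rho_j=r^{1-d}\int_0^r\Delta\rho_j\,z^{d-1}dz$. The constants of this section depend on $B$, but \emph{not on $s$ or $a$}.

The first lemma says that each time derivative costs $\lambda^{-\eps}$.

\begin{lemma}\label{point}
For an admissible jet, $\lambda^2/2\leq\rho\leq3\lambda^2/2$ on $r\leq a$, and for $0\leq j\leq n$,
\begin{align}
&|\Delta\rho_j|+|\partial_r^2\rho_j|+r^{-1}|\partial_r\rho_j|+r^{-2}|\rho_j-\rho_j(0)|\lesssim r^{-b_j},\label{P1}\\
&|\sigma_j|\lesssim\lambda^{-\eps j},\qquad|\chi_j|\lesssim r^{-1}\lambda^{-\eps j},\qquad|\mu_j|\lesssim r\lambda^{-\eps j}\quad(j\geq1).\label{P2}
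\end{align}
The bounds on $\sigma_j$ and $\mu_j$ hold for $j=n+1$ with an extra factor $\omega$. If $\phi$ is smooth on $[0,\infty)$, then $\partial_t^j\phi(\rho)$ is bounded for $j\leq n$, and is $O(\omega)$ for $j=n+1$.
\end{lemma}
\begin{proof}
Since $b_j<\min(2,d)$, two integrations of \eqref{J2} give \eqref{P1}. For $j=0$ they give $r^2/2\leq\rho-\rho(0)\leq3r^2/2$, and $|\rho(0)-\ell^2|\leq\ell^2/2$ by \eqref{J1}. This proves the bounds on $\rho$.

By \eqref{J1}, $|\rho_j(0)|\lesssim s^{n-j}=\ell^{2-\eps j}$. As $b_j\leq\eps j\leq2$, we obtain
\[
|\rho_j|+r|\partial_r\rho_j|\lesssim\lambda^{2-\eps j},
\]
and then $|M_j|\lesssim r\lambda^{2-\eps j}$ by \eqref{Mj}. Dividing by $\rho$ yields \eqref{P2}. For $j=n+1$ we use $|\rho_{n+1}|+|M_{n+1}|/r\lesssim\omega$ and $\lambda^{-2}\lesssim\lambda^{-\eps(n+1)}$. The last assertion holds because $\rho_0,\dots,\rho_n$ are bounded.
\end{proof}

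Call a monomial of $\cN_j$, $j\leq n+1$, \emph{ordinary} if all its factors are covered by lemma \ref{point}. This excludes only the factors $\mu_{n+2},\mu_{n+3},\sigma_{n+2}$ and $\chi_{n+1}$. An ordinary monomial has at most one factor of index $n+1$, hence
\begin{equation}\label{mono}
|\text{ordinary monomial of }\cN_j|\lesssim\omega\,r\lambda^{-\eps(j+2)}.
\end{equation}
The factor $\omega$ can be dropped when $j\leq n-2$. In the same way, using $b_k+b_l\leq b_{k+l}$ for $\cQ_j$,
\begin{equation}\label{GQ}
|\Gamma_j|\lesssim\lambda^{\kappa-\eps j},\qquad|\cQ_j|\lesssim r^{1-b_j},\qquad0\leq j\leq n.
\end{equation}

\begin{lemma}\label{ell}
For an admissible jet, $0\leq j\leq n$ and $0<r\leq a$,
\begin{align}
&\|\lambda\cN_j\|_{L^2(r<a)}+\|\lambda\cQ_j\|_{L^2(r<a)}\lesssim1,\label{EL2}\\
&r^{b_j}\Big(|\Gamma_j(r)|+|\Gamma_j(a)|+\int_r^a|F_j(z)|dz\Big)\lesssim a^\eps.\label{EL1}
\end{align}
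\end{lemma}
\begin{proof}
For $j\leq n$ all the monomials of $\cN_j$ are ordinary, except for $\mu_{n+2}$ in $\cN_n$. By \eqref{mono} and $\eps n=2$, their product with $\lambda$ is $O(\omega r^{-2\eps})$. So \eqref{EL2} follows from \eqref{L2w}, \eqref{GQ} and \eqref{J3}.

Since $b_j\geq\eps j-\nu$, we have $r^{b_j}|\Gamma_j(r)|\lesssim\lambda^{\kappa-\nu}\lesssim a^\eps$. This also bounds $r^{b_j}|\Gamma_j(a)|$. It remains to treat $F_j$. The coefficients $\partial_t^{j-i}(1/K)$ in \eqref{Ej} are bounded.

If $j\leq n-2$, then \eqref{mono} and \eqref{GQ} give
\begin{equation}\label{Fj}
|F_j|\lesssim r^{1-\eps(j+2)}+r^{1-b_j}.
\end{equation}
Hence $r^{b_j}|F_j|\lesssim r^{1-\nu-2\eps}+r\lesssim r^{-1/2}$, and
\[
r^{b_j}\int_r^a|F_j|dz\leq\int_0^az^{b_j}|F_j|dz\lesssim a^{1/2}.
\]
If $j=n-1$ or $j=n$, then \eqref{EL2} and the Cauchy-Schwarz inequality give
\[
\int_r^a|F_j|dz\lesssim\Big(\int_r^az^{-1-d}dz\Big)^{1/2}\lesssim r^{-d/2},
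\]
and we conclude since $b_j\geq d/2+\eps$.
\end{proof}

\section{Energy estimates}\label{secen}
For a radial solution, the top order energy is
\[
E(t)=\int_{\R^d}\frac{M_{n+2}^2}{\rho}+K(\rho)|\nabla\rho_{n+1}|^2 .
\]
We set
\[
y=(y_0,\dots,y_{n-1}),\qquad\cY=\prod_{j=0}^{n-1}\big[-2^{-j-1},2^{-j-1}\big].
\]
Let $a_0\leq1$, $B_0\geq1$ and $t_0=-s_0<0$. We say that a radial regular state is \emph{prepared} if the solution that it generates satisfies, at time $t_0$,
\begin{itemize}
\item[(D1)] $y\in\cY$ and $y_n=0$;
\item[(D2)] $|\Delta\rho_j-2d\,\delta_{j0}|\leq\frac12r^{-b_j}$ for $r\leq a_0$ and $0\leq j\leq n$;
\item[(D3)] $1/B_0\leq\rho\leq B_0$ for $r\geq a_0$, and $E+\sum_{j=1}^{n+1}\|M_j\|_{L^2}+\sum_{j=0}^n\|\nabla\rho_j\|_{L^2}\leq B_0$.
\end{itemize}
Such states are constructed in section \ref{secdata}, with $a_0$ and $B_0$ independent of $s_0$.

\begin{prop}\label{apriori}
Given $a_0$ and $B_0$, there exist $0<s_*\leq a\leq a_0$ with the following property. Let $s_0\leq s_*$, and consider a solution on $[t_0,t_1]$, $t_1<0$, with prepared data, such that $y(t)\in\cY$ on $[t_0,t_1]$. Then on this interval
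\begin{itemize}
\item[\rm(B1)] $E\leq B_0+1$;
\item[\rm(B2)] $|\Delta\rho_j-2d\,\delta_{j0}|\leq r^{-b_j}$ for $r\leq a$ and $0\leq j\leq n$;
\item[\rm(B3)] $|y_n|\leq2^{-n-1}$;
\item[\rm(B4)] $|\rho(t)-\rho(t_0)|\leq\rho(t_0)/2$ for $r\geq a/2$.
\end{itemize}
Moreover the jet of the solution is admissible on $r\leq a$, and the following bounds hold with constants independent of $s_0$ and $t_1$:
\begin{equation}\label{cont}
\|\rho\|_{W^{2,\infty}}+\|v\|_{L^\infty}+s\|\nabla v\|_{L^\infty}\lesssim1,\qquad|\rho_n(t,0)-\rho_n(t',0)|\lesssim|t-t'|^\eps.
\end{equation}
\end{prop}

\begin{proof}
The four inequalities are strict at time $t_0$, and the solution is smooth. By continuity, it is enough to assume that they hold on $[t_0,t_1]$ and to improve them. In this proof, constants in $\lesssim$ may depend on $a_0$ and $B_0$ but not on $a$, while constants $C_a$ may also depend on $a$. None depends on $s_0\leq a$.

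\medskip\noindent\textit{Step 1: Lower order norms.}
The bounds on $\rho$ in lemma \ref{point} only use \eqref{J1} and \eqref{J2}. With (B4) they show that $\rho\lesssim1$, hence $K(\rho)\sim1$. So (B1) controls $\|M_{n+2}\|_{L^2}$ and $\|\nabla\rho_{n+1}\|_{L^2}$. Integrating in time from (D3), and using $\|\dv M\|_{L^2}^2\leq\|M\|_{L^2}\|\nabla\dv M\|_{L^2}$, we find
\begin{gather}
\sum_{j=1}^{n+2}\|M_j\|_{L^2}+\|\nabla\rho\|_{L^2}+\sum_{j=1}^{n+1}\|\rho_j\|_{H^1}\lesssim1,\label{low}\\
\sum_{j=0}^n\|\rho_j(t)-\rho_j(t_0)\|_{H^1}\lesssim s_0,\qquad\|\rho_{n+1}(t)-\rho_{n+1}(t_0)\|_{L^2}\lesssim s_0^{1/2}.\label{close}
\end{gather}
By \eqref{sob}, the jet is admissible on $r\leq a$ with a constant $B$ \emph{independent of $a$}. All the estimates of section \ref{secell} are thus available.

\medskip\noindent\textit{Step 2: The exterior region.}
Let $\Omega=\{r>a/2\}$. On $\Omega$ we have $\rho\geq1/C_a$, by (D2), (D3) and (B4). Radial $H^1$ functions are bounded on $\Omega$. Therefore $\rho_j$ and $M_j$ are bounded there by $C_a$ for $j\leq n+1$.

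For $j\leq n$, each term of $\cN_j$ or $\partial_r\Gamma_j$ is then the product of bounded factors and of one factor, $M_i$ or $\partial_r\rho_i$, that is controlled in $L^2$ by \eqref{low}. Let
\[
X=1+\sum_{j=0}^n\|\partial_r\rho_j\|_{H^2(\Omega)}.
\]
The one dimensional Gagliardo-Nirenberg inequalities give $\|\partial_r\rho_j\|_{L^\infty(\Omega)}\leq C_aX^{1/4}$ and $\|\partial_r^2\rho_j\|_{L^2(\Omega)}\leq C_aX^{1/2}$. Hence $\|\cQ_j\|_{L^2(\Omega)}\leq C_aX^{3/4}$. Now \eqref{Ej} implies $X\leq C_aX^{3/4}$, so that
\begin{equation}\label{ext}
\sum_{j=0}^n\|\partial_r\rho_j\|_{H^2(\Omega)}\leq C_a.
\end{equation}
Interpolating between \eqref{close} and \eqref{ext}, we get for $0\leq j\leq n$
\begin{equation}\label{extclose}
\|\rho_j(t)-\rho_j(t_0)\|_{L^\infty(\Omega)}\leq C_as_0,\qquad\|\Delta\rho_j(t)-\Delta\rho_j(t_0)\|_{L^\infty(\Omega)}\leq C_as_0^{1/4}.
\end{equation}

\medskip\noindent\textit{Step 3: The top order equation.}
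Set $U=M_{n+2}$. We call a function $f$ \emph{negligible} if $\|\sqrt\rho f\|_{L^2}\leq C_a$, and we write $\simeq$ for equality up to negligible terms. All the terms discarded below are bounded in $L^2(\Omega)$ by \eqref{low} and \eqref{ext}. So we only have to check that their product with $\lambda$ is bounded in $L^2(r<a)$.

We multiply \eqref{Ej}, for $j=n+1$, by $K$. In the sum, the terms with $1\leq i\leq n$ are negligible by \eqref{EL2}. The term with $i=0$ is $O(\omega)$, since $\cN_0+\cQ_0$ is bounded. Thus
\[
\cN_{n+1}+K\partial_r\Delta\rho_{n+1}+\cQ_{n+1}\simeq K\partial_r\Gamma_{n+1}.
\]

Consider first $\cN_{n+1}$. By \eqref{mono}, the product of an ordinary monomial with $\lambda$ is $O(\omega r^{-3\eps})$, so these monomials are negligible. By the Leibniz rule, the other ones add up to
\[
\mu_{n+3}-(n+3)\sigma_1\mu_{n+2}-2\mu_1\sigma_{n+2}+2\mu_1\mu_{n+2}\Big(\chi_0+\frac{d-1}r\Big)+\mu_1^2\chi_{n+1}.
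\]
The last term is negligible, because $\lambda\mu_1^2/\rho\lesssim1$. Since $\rho\sigma_{n+2}=\partial_rU+(d-1)U/r$, the terms in $(d-1)/r$ cancel, and
\[
\cN_{n+1}\simeq\frac{\partial_tU}\rho-(n+3)\frac{\rho_1U}{\rho^2}-\frac{2M_1\partial_rU}{\rho^2}+\frac{2M_1\partial_r\rho\,U}{\rho^3}.
\]
Next, lemma \ref{point} gives
\[
\cQ_{n+1}=\partial_r(K(\rho))\,(\Delta\rho_{n+1}+\partial_r^2\rho_{n+1})+O\big(|\partial_r\rho_{n+1}|+\omega+r^{1-b_{n+1}}\big).
\]
As $\partial_r^2(K(\rho))$ is bounded, it follows from \eqref{L2w} that
\[
K\partial_r\Delta\rho_{n+1}+\cQ_{n+1}\simeq\partial_r\dv(K\nabla\rho_{n+1}).
\]
Finally $\lambda|\partial_r\rho\,\Gamma_{n+1}|\lesssim\omega\lambda^{\kappa-\eps}\lesssim\omega$, so that $K\partial_r\Gamma_{n+1}\simeq\partial_r(K\Gamma_{n+1})$. To summarize, for some negligible $\mathcal R$,
\begin{equation}\label{top}
\frac{\partial_tU}\rho+\partial_r\dv(K\nabla\rho_{n+1})=(n+3)\frac{\rho_1U}{\rho^2}+\frac{2M_1\partial_rU}{\rho^2}-\frac{2M_1\partial_r\rho\,U}{\rho^3}+\partial_r(K\Gamma_{n+1})+\mathcal R.
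\end{equation}

\medskip\noindent\textit{Step 4: The energy identity.}
We multiply \eqref{top} by $U$ and integrate over $\R^d$. Recall that $\dv U=\partial_t\rho_{n+1}$ and $\dv M_1=\rho_1$. An integration by parts gives
\[
\int\frac{M_1}{\rho^2}\partial_r(U^2)-\frac{2M_1\partial_r\rho}{\rho^3}U^2=-\int\frac{\rho_1}{\rho^2}U^2,
\]
and we obtain
\begin{equation}\label{identity}
\frac12\frac{dE}{dt}=\Big(n+\frac32\Big)\int\frac{\rho_1}\rho\,\frac{U^2}\rho+\frac12\int K'\rho_1|\nabla\rho_{n+1}|^2-\int K\Gamma_{n+1}\,\rho_{n+2}+\int\mathcal RU .
\end{equation}
The second and fourth terms are bounded by $C_a$.

The first term is critical, since $\rho_1/\rho$ is of size $1/s$ at $r=0$, but it has a favorable sign. Indeed $\rho_1(t,0)=(y_1-n)s^{n-1}<0$. By \eqref{P1} and $b_1=0$,
\[
\rho_1(t,r)\leq\rho_1(t,r)-\rho_1(t,0)\lesssim r^2\lesssim\rho(t,r),\qquad r\leq a .
\]
On $\Omega$ we have $|\rho_1|\leq C_a\rho$. The first term is therefore at most $C_a$.

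The third term is integrated by parts in time. With
\begin{align*}
\mathcal C&=\int K\rho_{n+1}\Big(\Gamma_{n+1}-\frac12\Gamma'\rho_{n+1}\Big),\\
\mathcal D&=\int K\rho_{n+1}\Big(\Gamma_{n+2}-\Gamma'\rho_{n+2}-\frac12\Gamma''\rho_1\rho_{n+1}\Big)+K'\rho_1\rho_{n+1}\Big(\Gamma_{n+1}-\frac12\Gamma'\rho_{n+1}\Big),
\end{align*}
we have $\int K\Gamma_{n+1}\rho_{n+2}=\mathcal C'-\mathcal D$. Each bracket is a sum of terms $\rho^m\Gamma^{(m)}\Pi$, whose indices are at most $n+1$ and add up to at most $n+2$. On $r\leq a$, both integrands are thus $O(\omega^2r^{\kappa-2-2\eps})$. By \eqref{L2w} and \eqref{eps}, this region contributes at most a constant times
\[
\int_0^ar^{\kappa-\nu-2\eps-1}dr\lesssim a^\eps .
\]
This is where the restriction on $\gamma$ is used. The region $r\geq a$ contributes at most $C_a$ to $\mathcal D$. By \eqref{close} and \eqref{extclose}, its contribution to $\mathcal C$ varies by at most $C_as_0^{1/2}$ on $[t_0,t_1]$. We conclude that $(E/2+\mathcal C)'\leq C_a$, and
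\begin{equation}\label{B1}
E(t)-B_0\leq Ca^\eps+C_as_0^{1/2},
\end{equation}
with $C$ independent of $a$.

\medskip\noindent\textit{Conclusion.}
We integrate \eqref{Ej} from $r$ to $a$:
\[
\Delta\rho_j(t,r)=\Delta\rho_j(t,a)+\Gamma_j(t,r)-\Gamma_j(t,a)-\int_r^aF_j\,dz .
\]
By (D2), \eqref{extclose} and \eqref{EL1},
\begin{equation}\label{B2}
r^{b_j}|\Delta\rho_j-2d\,\delta_{j0}|\leq\frac12+C_as_0^{1/4}+Ca^\eps,\qquad r\leq a.
\end{equation}
Next, by \eqref{P1} and \eqref{J3}, for any $r\leq a$,
\[
|\rho_n(t,0)-\rho_n(t',0)|\lesssim r^\nu+|t-t'|\,\omega(r).
\]
The choice $r=|t-t'|$ gives the H\"older estimate in \eqref{cont}. As $y_n(t_0)=0$, it implies $|y_n|\lesssim s_0^\eps$.

We now choose $a$ such that $Ca^\eps\leq1/8$ in \eqref{B1} and \eqref{B2}, and then $s_*$ small enough. This improves (B1), (B2) and (B3), while (B4) is improved by \eqref{extclose}. The first bound in \eqref{cont} follows from step 2 and lemma \ref{point}, which gives $|v|\lesssim r\lambda^{-\eps}$ and $|\nabla v|\lesssim\lambda^{-\eps}\leq1/s$ on $r\leq a$.
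\end{proof}

\section{Construction of the initial data}\label{secdata}
At time $t_0$ the density is of order $s_0^n$ at the origin, and yet $n+1$ time derivatives must be bounded independently of $s_0$. We achieve this by solving the equations \eqref{Ej} as a system in the variable $r$.

\begin{prop}\label{data}
Let $(\rho^\sharp,v^\sharp)$ be a radial regular state. For every small enough $a_0$ there exists $B_0$ such that the following holds for all $s_0\leq a_0$. There is a family $(\rho^y,v^y)_{y\in\cY}$ of prepared states, continuous in $H^\infty$, such that $(\rho^y,v^y)=(\rho^\sharp,v^\sharp)$ for $r\geq2a_0$, and such that the corresponding solution satisfies $y(t_0)=y$.
\end{prop}

\begin{proof}
\textit{Step 1: A fixed point.} Set $a=2a_0$ and $s=s_0$. We consider the families $f=(f_0,\dots,f_n)$ of continuous functions on $(0,a]$ such that
\[
\|f\|:=\max_j\,\sup_r\,r^{b_j}|f_j(r)|\leq1/2 .
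\]
To $f$ and $y\in\cY$ we associate a jet. For $j\leq n$, $\rho_j$ solves $\Delta\rho_j=2d\,\delta_{j0}+f_j$, with $\rho_j(0)$ given by \eqref{yj} and $y_n=0$. We take $\rho_{n+1}=M_{n+2}=0$. This jet is admissible with $B=1$. Define
\[
(\Phi f)_j(r)=\Gamma_j(r)-\Gamma_j(a)-\int_r^aF_j\,dz,\qquad0\leq j\leq n .
\]
Lemma \ref{ell} gives $\|\Phi f\|\lesssim a^\eps$.

Let $(\tilde f,\tilde y)$ be another pair, and $\delta=\|f-\tilde f\|+|y-\tilde y|$. The proof of lemma \ref{point} shows that $|\rho-\tilde\rho|\lesssim\delta\lambda^2$. It also shows that each factor estimated there differs between the two jets by at most $\delta$ times its bound. The same is true for the coefficients $\rho^m\Gamma^{(m)}(\rho)$. Since $\Gamma_j$ and $F_j$ are sums of products of such factors, the proof of lemma \ref{ell} gives $\|\Phi f-\Phi\tilde f\|\lesssim a^\eps\delta$.

For $a_0$ small, $\Phi$ is thus a contraction. Its fixed point depends continuously on $y$. The corresponding jet satisfies (D1), (D2), and \eqref{Ej} for $0\leq j\leq n$.

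\medskip\noindent\textit{Step 2: Regularity.}
For fixed $s_0$, we have $\lambda\geq\ell>0$, so $\Gamma_j$ is bounded and $F_j=O(r^{1-b_n})$. As $b_n<2$, the functions $f_j$ are bounded, and then $F_j=O(r)$. In Cartesian coordinates, the vector field $F_jx/r$ is a smooth function of the $\rho_i$, $\nabla\rho_i$, $\nabla^2\rho_i$, $M_i$ and $\nabla M_i$. Here $M_i$ is the gradient of a solution of $\Delta\psi=\rho_i$. Elliptic regularity applied repeatedly to \eqref{Ej} shows that the jet is $C^\infty$ in the ball $r<a$, with bounds uniform in $y$. By interpolation, it depends continuously on $y$ in $C^\infty$.

On $a_0/2\leq r\leq2a_0$ we have $\rho\geq a_0^2/8$, and \eqref{Ej} is a regular system of ordinary differential equations. On this interval all the derivatives of the jet are therefore bounded uniformly in $y$ \emph{and} $s_0$.

\medskip\noindent\textit{Step 3: Truncation.}
Let $\zeta=\zeta_0(r/a_0)$, where $\zeta_0$ is smooth, takes values in $[0,1]$, equals $1$ on $[0,1]$ and vanishes on $[3/2,\infty)$. Set
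\begin{equation}\label{glue}
\rho^y=\zeta\rho_0+(1-\zeta)\rho^\sharp,\qquad v^y=-\zeta\mu_1+(1-\zeta)v^\sharp .
\end{equation}
This is a radial regular state. The function $F_j$ depends on $M_{j+2}$ only through the term $-M_{j+2}/(K\rho)$, so \eqref{Ej} determines $M_{j+2}$ from $\rho,M_1,\dots,M_{j+1}$. By induction, the time derivatives at $t_0$ of the solution with data \eqref{glue} coincide with our jet on $r\leq a_0$. This gives (D1) and (D2).

On $r\leq a_0$, the energy density vanishes, and the other norms in (D3) are bounded by lemma \ref{point} and \eqref{L2w}. On $r\geq a_0/2$, the state $(\rho^y-\rho_*,v^y)$ is bounded in $H^\infty$ and $\rho^y$ is bounded below, uniformly in $y$ and $s_0$. All the time derivatives at $t_0$ are then bounded in $H^\infty$ in this region. This proves (D3).
\end{proof}

\section{Proof of the main result}\label{secproof}
We fix $a_0\leq R/2$ and $B_0$ as in proposition \ref{data}, then $a$ and $s_*$ as in proposition \ref{apriori}, and finally $s_0\leq s_*$.

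\paragraph{Selection of the data}
For $\bar y\in\cY$, consider the solution with data $(\rho^{\bar y},v^{\bar y})$ at time $t_0$. Let $t^*(\bar y)$ be the supremum of the times $t_1<0$ such that this solution exists, and satisfies $y(t)\in\cY$, on $[t_0,t_1]$. We claim that $t^*(\bar y)=0$ for some $\bar y$.

Suppose on the contrary that $t^*<0$ on $\cY$. Proposition \ref{apriori} applies on $[t_0,t^*)$. By \eqref{cont}, (B4), the bound $\rho\geq\ell^2/2$ on $r\leq a$ and theorem \ref{lwp}, the solution extends beyond $t^*$. Hence $y(t^*)\in\partial\cY$. From the definition \eqref{yj},
\[
s\,\frac{dy_j}{dt}=(n-j)\,y_j+y_{j+1},\qquad0\leq j\leq n-1 .
\]
Up to time $t^*$ we have $|y_{j+1}|\leq2^{-j-2}$; for $j=n-1$ this is (B3). So at any time $t\leq t^*$ where $|y_j|=2^{-j-1}$,
\[
s\,\frac{d|y_j|}{dt}\geq2^{-j-1}-2^{-j-2}>0 .
\]
In other words, $y(t)$ leaves $\cY$ transversally as soon as it touches $\partial\cY$. By continuous dependence on the data, $t^*$ is a continuous function of $\bar y$, and $t^*=t_0$ on $\partial\cY$. The map $\bar y\mapsto y(t^*(\bar y))$ is then a continuous retraction of $\cY$ onto $\partial\cY$. This contradicts Brouwer's theorem, and proves the claim.

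\paragraph{Asymptotics}
The selected solution is smooth on $[t_0,0)$, and satisfies the conclusions of proposition \ref{apriori} on this whole interval. This gives the bounds on $\rho$ and $v$ stated in theorem \ref{main}.

Let $h(t)=\rho(t,0)$. Since $y$ is bounded, $h^{(j)}(t)\to0$ as $t\to0$ for $j<n$. By \eqref{cont} and (B3), $h^{(n)}(t)=(-1)^nn!\,c+O(s^\eps)$ for some $c\in[1/2,3/2]$. Integrating from $t=0$, we obtain
\[
h(t)=c\,s^n\big(1+O(s^\eps)\big),\qquad h'(t)=-nc\,s^{n-1}\big(1+O(s^\eps)\big).
\]
Thus $h(t)\to0$, and the lifespan is exactly $T=s_0\leq R$. Moreover $\dv v(t,0)=-h'/h\sim n/s$.

By (B2) we have $|\Delta\rho_1|\leq1$, so that $\Delta\rho(t,0)=2dk+O(s)$ for some $k\in[1/2,3/2]$. By \eqref{Ej}, \eqref{GQ} and \eqref{Fj} with $j=0$,
\[
\Delta\rho(t,r)=\Delta\rho(t,0)+O(\lambda^\kappa+r).
\]
Two integrations in $r$ give $\rho=(cs^n+kr^2)(1+o(1))$ as $(s,r)\to(0,0)$. Finally \eqref{Mj} and \eqref{P1} give $M_1=h'(t)r/d+O(r^3)$, and the expansion of $v=-M_1/\rho$ follows. A translation in time ends the proof of theorem \ref{main}. \qed

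\appendix
\section{Data of small energy}
We prove corollary \ref{dense}. Let $(\rho^\sharp,v^\sharp)$ be a radial regular state. On the support of $\zeta$, lemma \ref{point} gives $\rho_0\lesssim a_0^2$, $|\nabla\rho_0|\lesssim a_0$ and $|\mu_1|\lesssim1$, with constants independent of $a_0$. So by \eqref{glue}, uniformly in $y$ and $s_0$,
\[
\|\rho^y-\rho^\sharp\|_{H^1}^2+\|v^y-v^\sharp\|_{L^2}^2\leq C\rho^\sharp(0)^2\,a_0^{d-2}+C^\sharp a_0^d ,
\]
where only $C^\sharp$ depends on $(\rho^\sharp,v^\sharp)$. The lifespan of the selected solution is at most $a_0$. For $d=3$ it suffices to let $a_0\to0$.

For $d=2$, points have zero capacity. For any $\delta\in(0,1)$ there is thus a radial $\theta\in C_c^\infty(\R^2)$ with $0\leq\theta\leq1$, $\theta(0)=1$ and $\|\theta\|_{H^1}\leq\delta$. We first replace $\rho^\sharp$ by $(1-(1-\delta)\theta)\rho^\sharp$. This changes it by $O(\delta)$ in $H^1$, and multiplies its value at the origin by $\delta$. We then take $\delta$ small, and $a_0$ small depending on $\delta$.

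In both cases the densities remain bounded by a fixed constant. Since $g'$ is integrable at $0$, we have $|G(\rho)|\lesssim(\rho-\rho_*)^2$ on bounded subsets of $[0,\infty)$. The energy is therefore arbitrarily small when we start from $(\rho^\sharp,v^\sharp)=(\rho_*,0)$. \qed

\begin{thebibliography}{99}
\bibitem{ABB} R. Almgren, A. Bertozzi, M. Brenner. Stable and unstable singularities in the unforced Hele-Shaw cell. \emph{Phys. Fluids} 8 (1996).
\bibitem{Aud1} C. Audiard. Existence of multi-traveling waves in capillary fluids. arXiv preprint, 2018.
\bibitem{Aud2} C. Audiard. On the time of existence of solutions of the Euler-Korteweg system. arXiv:1906.01385.
\bibitem{AH} C. Audiard, B. Haspot. Global well-posedness of the Euler-Korteweg system for small irrotational data. \emph{Comm. Math. Phys.} 351 (2017).
\bibitem{BDD1} S. Benzoni-Gavage, R. Danchin, S. Descombes. Well-posedness of one-dimensional Korteweg models. \emph{Electron. J. Differential Equations} 2006, no. 59.
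\bibitem{BDD2} S. Benzoni-Gavage, R. Danchin, S. Descombes. On the well-posedness for the Euler-Korteweg model in several space dimensions. \emph{Indiana Univ. Math. J.} 56 (2007).
\bibitem{BT} J. C. Burton, P. Taborek. Two-dimensional inviscid pinch-off: an example of self-similarity of the second kind. \emph{Phys. Fluids} 19 (2007).
\bibitem{CDS} R. Carles, R. Danchin, J.-C. Saut. Madelung, Gross-Pitaevskii and Korteweg. \emph{Nonlinearity} 25 (2012).
\bibitem{CH} F. Charve, B. Haspot. Existence of global strong solution and vanishing capillarity-viscosity limit in one dimension for the Korteweg system. \emph{SIAM J. Math. Anal.} 45 (2013).
\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle. Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations. \emph{Rev. Mat. Iberoam.} 27 (2011).
\bibitem{CS} D. Coutand, S. Shkoller. Well-posedness in smooth function spaces for moving-boundary 1-D compressible Euler equations in physical vacuum. \emph{Comm. Pure Appl. Math.} 64 (2011).
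\bibitem{HMZ} X. Huang, W. Meng, X. Zhang. Global regularity of the multi-dimensional compressible Navier-Stokes-Korteweg system with large initial data. arXiv:2602.00455.
\bibitem{KTY} H. Kurabe, R. Takada, T. Yoshizawa. Lower bounds for the lifespan of solutions to the Euler-Korteweg equations. arXiv:2609.21244.
\bibitem{Liu} Y. Liu. Instability and blow-up of solutions to a generalized Boussinesq equation. \emph{SIAM J. Math. Anal.} 26 (1995).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel. On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations. \emph{Invent. Math.} 227 (2022).
\bibitem{MZ} F. Merle, H. Zaag. Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$. \emph{Duke Math. J.} 86 (1997).
\bibitem{PS} M. C. Pugh, M. J. Shelley. Singularity formation in thin jets with surface tension. \emph{Comm. Pure Appl. Math.} 51 (1998).
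\bibitem{RS} P. Rapha\"el, R. Schweyer. Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow. \emph{Anal. PDE} 7 (2014).
\end{thebibliography}
\end{document}
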